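\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\std}{\mathrm{std}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Infinitely many contact embeddings in one formal class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 3$, a codimension $2$ contact embedding in $(S^{2n-1},\xi_{\std})$ that bounds a symplectic divisor is formally isotopic to infinitely many pairwise non-isotopic contact embeddings. This settles the remaining case $n=3$ of a conjecture of Casals and Etnyre. It also applies to the standard $S^{2n-3}$ and to the boundary of every Liouville hypersurface. The same conclusion holds for null-homologous codimension $2$ embeddings of overtwisted manifolds in any closed contact manifold of dimension at least $5$. On the way, we show that every closed almost contact manifold of dimension at least $5$ carries a tight contact structure.
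\end{abstract}
\maketitle

\section{Introduction}

Contact embeddings of codimension at least $4$ are classified by their formal data. In codimension $2$ and ambient dimension at least $5$, every formal class still contains a contact embedding \cite{CPP}, but it may contain several. Casals and Etnyre \cite{CE} gave the first examples, two embeddings of $(ST^*S^{n-1},\xi_{\std})$ in $(S^{2n-1},\xi_{\std})$ for each $n\ge3$, and conjectured that there are infinitely many \cite[Conjecture 1.5]{CE}. Zhou \cite{Zhou} proved this for $n\ge4$ and found three embeddings for $n=3$. Avdek \cite{Avdek} showed that many other formal classes contain at least two isotopy classes. Among them are the class of the standard $S^{2n-3}\subset S^{2n-1}$ and, more generally, the class of the boundary of any Liouville hypersurface in the standard sphere. We show that each of these contains infinitely many.

Contact submanifolds in this paper are closed, non-empty and of codimension $2$. We call a contact embedding \emph{infinitely non-simple} if it is formally isotopic to infinitely many contact embeddings whose images are pairwise not contact isotopic. Let $W$ be a Weinstein domain with completion $\wh W$. A contact submanifold $V\subset\partial W$ \emph{bounds a divisor} if there is a properly embedded symplectic submanifold $H\subset\wh W$ that agrees with the cone on $V$ outside a compact set.

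\begin{theorem}\label{thm:main}
Let $W$ be a Weinstein domain of dimension $2n\ge6$ with $SH^*(W;\Z)=0$, for example the standard ball. If $V\subset\partial W$ is null-homologous and bounds a divisor, then its inclusion is infinitely non-simple.
\end{theorem}

\begin{corollary}\label{cor:main}
For every $n\ge3$, the boundary of every Liouville hypersurface in $(S^{2n-1},\xi_{\std})$ is infinitely non-simple. This includes the standard $S^{2n-3}$, the bindings of supporting open books, and the contact push-offs of closed Legendrians. In particular, the conjecture of Casals and Etnyre holds for all $n\ge3$.
\end{corollary}

The bound on $n$ is sharp, since transverse unknots in $(S^3,\xi_{\std})$ are determined by their self-linking number \cite{El}. An overtwisted manifold never bounds a divisor. Our second theorem treats this opposite extreme, with no assumption on the ambient contact structure.

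\begin{theorem}\label{thm:ot}
Let $Y$ be a closed connected contact manifold of dimension at least $5$. If $V\subset Y$ is null-homologous and has an overtwisted component, then its inclusion is infinitely non-simple.
\end{theorem}

The proof needs tight contact structures on branched covers whose topology we do not control. These are supplied by the following result.

\begin{theorem}\label{thm:tight}
Every almost contact structure on a closed manifold of dimension at least $5$ is homotopic to a contact structure with non-zero contact homology, and hence to a tight one.
\end{theorem}

The arguments of \cite{CE,Zhou} pass to the double branched cover and compute the symplectic cohomology of a filling. To obtain an invariant of the boundary, \cite{Zhou} uses asymptotic dynamical convexity, which fails for the examples there when $n=3$. We proceed differently. Moving a Legendrian once around $V$ and through itself makes it loose, but does not change the isotopy class of a lift to a cyclic cover of the complement of $V$. We apply this move to the attaching spheres of a smoothly trivial Weinstein cobordism. The cobordism becomes flexible, so the ambient manifold is unchanged, while the covers retain the rigidity of the original cobordism.

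For Theorem \ref{thm:main}, this produces an immersed exotic ball in the complement of a divisor, whose double point loops link the divisor at least $m$ times. A non-squeezing argument bounds $m$ in terms of the contact isotopy class of $V$ alone. For Theorem \ref{thm:ot}, it makes the $p$-fold branched cover tight for any chosen $p$, whereas for a fixed embedding all covers of high degree are overtwisted.

\begin{remark}
Several ideas come from earlier work. Legendrians that are loose in a contact manifold but not in the complement of a contact submanifold appear in work of C\^ot\'e and Fauteux-Chapleau \cite{CFC}, and the subflexible domains of Murphy and Siegel \cite{MS} are a related phenomenon. Our bound on $m$ is modelled on Sikorav's bound for rational Lagrangians \cite{Sik}. Attaching the handles of two cobordisms at once is a device of Lazarev \cite{Laz}. Overtwistedness of high branched covers goes back to \cite{NP,Giro}. The proof of Theorem \ref{thm:tight} combines an iterated version of Wendl's binding sum \cite{Wendl} with the surgery method of Bowden, Crowley and Stipsicz \cite{BCS}. Transporting tightness along Weinstein cobordisms is the strategy of \cite{BGMZ}, and domination of non-zero degree by tight manifolds was proved in \cite{ACS}.
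\end{remark}

We do not prove that \emph{every} contact embedding in the standard sphere is infinitely non-simple. The case that remains is discussed in \S\ref{s:rest}.

\section{Construction of the embeddings}

From now on $n\ge3$, $(Y,\xi)$ is a closed connected cooriented contact manifold of dimension $2n-1$, and $j\colon V\to Y$ is the inclusion of a contact submanifold. Cobordisms run from the concave (lower) to the convex (upper) boundary.

Let $C$ be a Weinstein cobordism from $Y$. The stable manifolds of its critical points meet $Y$ in a compact set $\Sigma$, the \emph{support} of $C$, which is a finite union of isotropic submanifolds. The Liouville flow lines starting in $Y\setminus\Sigma$ sweep out a piece of the symplectization. For a neighborhood $\cO$ of $\Sigma$, let $C_\cO$ be the complement in $C$ of the flow lines starting outside $\cO$. A contact embedding of $\cO$ in another contact manifold lets us attach the same handles there, after a rescaling. We call this \emph{transplanting} $C$.

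Let $E$ be the complement of a small open tubular neighborhood of $V$. We call $C$ a \emph{$V$-concordance} if $\Sigma\cap V=\emptyset$ and $E\to C_E$ is a simple homotopy equivalence. The second condition depends only on the homotopy classes of the attaching maps, and it is preserved by pushouts. The Liouville flow carries $V$ to a contact submanifold of the upper boundary.

\begin{lemma}\label{lem:flex}
Let $C$ be a flexible $V$-concordance from $Y$ to $Y'$. There is a contactomorphism $h\colon Y'\to Y$ whose restriction to $V\subset Y'$ is formally isotopic to $j$. If $Y=\partial W$, there is a symplectomorphism $\wh{W\cup C}\to\wh W$ that agrees at infinity with the symplectization of $h$.
\end{lemma}

\begin{proof}
Seen from above, the handles of $C_E$ have index at least $n\ge3$. So the upper boundary carries the fundamental group, and $C_E$ is an $s$-cobordism which is trivial along its side. The proof of the $s$-cobordism theorem deforms the Morse function $\varphi_0$ of $C$ to a function $\varphi_1$ without critical points. The deformation takes place inside $C_E$ and creates no critical points of index greater than $n$. Since $C$ is flexible, \cite[Theorem 14.1]{CiE} covers it by a homotopy of Weinstein structures $(\omega_u,Z_u,\varphi_u)$, fixed near $Y$ and fixed up to scaling near $Y'$.

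Write $C=Y\times[0,1]$ so that $\varphi_1$ is the projection $t$, using the flow lines of $Z_0$ near $V$. The restriction of $\omega_u$ to $Y\times\{t\}$ defines an almost contact structure $\eta_{u,t}$ on $Y$. We may choose these so that:
\begin{itemize}
\item $\eta_{0,t}=\xi$ near $V$;
\item $\eta_{u,0}=\xi$, and $\eta_{u,1}$ is the contact structure of $Y'$;
\item $\eta_{1,t}$ is a contact structure, and the holonomy of $Z_1$ gives an isotopy $\psi_t$ with $\psi_t^*\eta_{1,t}=\xi$.
\end{itemize}
By homotopy lifting, there are automorphisms $A_{u,t}$ of $TY$ carrying $\eta_{0,t}$ to $\eta_{u,t}$, equal to the identity when $u=0$ or $t\in\{0,1\}$. For each $t$, the embedding $\psi_t^{-1}\circ j$ and the monomorphisms $d\psi_t^{-1}\circ A_{u,t}\circ dj$, $u\in[0,1]$, form a formal contact embedding in $(Y,\xi)$. It is genuine for $t=0,1$. So we can take $h=\psi_1^{-1}$.

Finally, the Weinstein homotopy identifies the completions of $W\cup C$ for $u=0$ and $u=1$ by a symplectomorphism that induces the identity of $Y'$ at infinity \cite[Proposition 11.8]{CiE}. The Liouville flow identifies the second completion with $\wh W$.
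\end{proof}

Let $U_0=\{z_n=0\}\subset S^{2n-1}\subset\C^n$ be the standard contact sphere of codimension $2$.

\begin{lemma}\label{lem:shrink}
Let $U\subset S^{2n-1}$ be contact isotopic to $U_0$, and let $K\subset S^{2n-1}$ be a compact set that misses a point of $U$. Then there are an open ball $\mathcal B\supset K$ and a contact embedding $e\colon\mathcal B\to Y$ with $e^{-1}(V)=U\cap\mathcal B$. Its image can be taken in any neighborhood of a given point of $V$.
\end{lemma}

\begin{proof}
By isotopy extension we may assume $U=U_0$. The Cayley transform identifies the complement of a point of $U_0$ in $(S^{2n-1},U_0)$ with the standard pair $(\R^{2n-1},\R^{2n-3})$. Contact dilations preserve this pair and shrink compact sets to the origin. Near the origin, it is the local model of $(Y,V)$.
\end{proof}

The next lemma is the move on which both main theorems rest. If an immersion of a simply connected manifold identifies two points, we call the image of a path between them a \emph{double point loop}.

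\begin{lemma}\label{lem:finger}
Let $\Lambda\subset Y\setminus V$ be a link of Legendrian spheres. There is a regular homotopy $\Lambda_t$ of Legendrian immersions in $Y\setminus V$, starting at $\Lambda$, such that:
\begin{enumerate}
\item $\Lambda_1$ is embedded and is a loose link in $Y$, with loose charts in small balls around points of $V$;
\item different components stay disjoint, and every double point loop is freely homotopic in $Y\setminus V$ to a meridian of $V$, with one of its orientations.
\end{enumerate}
In particular, in a cyclic cover of $Y\setminus V$ on which the meridians act non-trivially, any choice of one lift for each component turns $\Lambda_t$ into a Legendrian isotopy.
\end{lemma}

\begin{proof}
We first build a model in $(S^{2n-1},U_0)$. Let $L=S^{2n-1}\cap\R^n$ and $N=L\cap U_0\cong S^{n-2}$. Write points of $\C^n$ as $(z',z_n)$. Use the coordinates $(z'/|z'|,z_n/|z'|)\in U_0\times\C$ and a standard neighborhood of the Legendrian $N\subset U_0$. They identify a neighborhood of $N$ in $S^{2n-1}$ with
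\[
Q=D^*_\delta N\times B,\qquad \text{with contact form } dz-y\,dx-\lambda_{\mathrm{can}},
\]
where $B\subset\R^3$ is a small ball around $0$. Here $U_0=\{x=y=0\}$ and $L=N\times\{y=z=0\}$. After shrinking $Q$, these coordinates extend to a standard neighborhood of $L$ in $J^1L$.

Fix a small $x_0>0$, and let $\Delta\subset L\setminus N$ be the disc bounded by $\{x=x_0\}$. Let $f\ge0$ be a function on $\Delta$ with a single critical point, equal to $x-x_0$ on $\Delta\cap Q$. For small $\epsilon$, the front $z=\pm\epsilon f^{3/2}$ defines a standard Legendrian unknot $S_0$ in a Darboux ball disjoint from $U_0$. We have $S_0\cap Q=N\times\gamma_0$, where $\gamma_0\subset B$ is a Legendrian arc. Its projection $c_0$ to the $(x,y)$-plane is an embedded parabola that misses the origin.

Push a thin finger out of $c_0$, once around the origin, and back across $c_0$. The new arc has two crossings. The first cuts off an embedded loop, bounding a disc of some area $a$ that contains the origin and no other part of the arc. The loop cut off by the second crossing consists of the first loop and the oppositely oriented boundary of the bigon at the tip of the finger. Its signed area is therefore $\pm(a-b)$, where $b$ is the area of the bigon. Enlarge the bigon until $b>a$.

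All these areas can be taken as small as we like, and a small bump far from the finger keeps $\int y\,dx$ constant. The arcs therefore lift to a Legendrian regular homotopy $\gamma_t$ in $B$, fixed near the ends and missing the $z$-axis. Every crossing that occurs cuts off a loop of winding number $\pm1$ about the origin. The arc $\gamma_1$ is embedded, because $0<a<b$. If we ignore the $z$-axis, we can shrink the first loop to a tiny kink while keeping $a<b$. This is a Legendrian isotopy, so $\gamma_1$ is a stabilized arc in $B$.

Let $S_t$ be obtained from $S_0$ by replacing $N\times\gamma_0$ with $N\times\gamma_t$. It misses $U_0$, and its double point loops are meridians of $U_0$. Since $N$ is closed and $\gamma_1$ is stabilized, $Q$ contains a loose chart for $S_1$; see \cite{Mur} and \cite[\S2.1]{CMP}.

By Lemma \ref{lem:shrink}, we can place one copy of this model in $Y$ for each component of $\Lambda$, in disjoint balls that miss $\Lambda$. Take the Legendrian connected sum \cite{DR} of each component with its copy of $S_0$, along isotropic arcs that avoid $V$ and all copies of $Q$. Each $S_0$ is a standard unknot in a Darboux ball in $Y\setminus(V\cup\Lambda)$. So the new link is Legendrian isotopic to $\Lambda$ in $Y\setminus V$. Now apply the homotopies $S_t$.
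\end{proof}

\section{Proof of the fillable case}

We use one exotic ball and one capacity. The facts needed are the following.
\begin{enumerate}
\item There are a field $\K$ and a contractible Weinstein domain $(X,\lambda_X)$ of dimension $2n$ with $SH^*(X;\K)\ne0$. In dimension $4$, Ramanujam's surface is an example \cite{SS}, \cite[\S5]{Sei}. One raises the dimension by multiplying with $D^*S^1$ and killing the fundamental group with a subcritical $2$-handle \cite[Lemma 5.1]{McL}. We fix $X$ and work over $\K$.
\item For a Liouville domain $U$, let $c(U)\in(0,\infty]$ be the infimum of the $\tau$ for which the unit vanishes in the truncated group $SH^{<\tau}(U)$. It is finite exactly when $SH^*(U)=0$, and it scales linearly with the Liouville form. The disc $D(A)$ of area $A$ has $c=A$. By Viterbo transfer, $c$ is monotone under exact symplectic embeddings of codimension $0$ \cite{Vit,GH}.
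\item The Floer complex of a split Hamiltonian is a tensor product, on which the action is additive. The proof of the K\"unneth theorem \cite[\S3]{Oan} (see also \cite{Gro}) turns this into unit-preserving maps
\[
SH^{<\tau/2}(U_1)\otimes SH^{<\tau/2}(U_2)\to SH^{<\tau}(U_1\times U_2)\to SH^{<2\tau}(U_1)\otimes SH^{<2\tau}(U_2).
\]
Since $\K$ is a field, it follows that
\begin{equation}\label{eq:prod}
\tfrac12\min\{c(U_1),c(U_2)\}\le c(U_1\times U_2)\le2\min\{c(U_1),c(U_2)\}.
\end{equation}
Corners of products are rounded, with an arbitrarily small error that we suppress.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $Y=\partial W$, and let $\lambda$ be the Liouville form of $\wh W$. Call a divisor $H\subset\wh W$ \emph{$m$-linked} if, for some $\epsilon>0$, there is a symplectic immersion
\[
\iota\colon (X,\epsilon\,d\lambda_X)\to\wh W\setminus H
\]
with the following property: every double point loop bounds a disc in $\wh W$ whose intersection number with $H$ has absolute value at least $m$. Let $\mu(V)$ be the supremum of the $m$ for which $V$ bounds an $m$-linked divisor.

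A contact isotopy of $V$ extends to $Y$, and then to a Hamiltonian isotopy of $\wh W$ that is homogeneous at infinity. So $\mu(V)$ is an invariant of contact isotopy. The theorem follows from the next two claims.

\begin{claim}\label{c:finite}
$\mu(V)<\infty$ for every null-homologous contact submanifold $V\subset Y$.
\end{claim}

\begin{proof}
Choose a contact form $\alpha$ whose Reeb field $R$ is tangent to $V$. Choose $s\colon Y\to\C$ that vanishes transversally exactly on $V$ and induces its normal orientation. Put $\beta=\frac1{2\pi}d\arg s$. Since $ds(R)$ vanishes on $V$, there is $\kappa>0$ with $|\beta(R)|\le\kappa$ on $Y\setminus V$. Write $\lambda=r\alpha$ on the symplectization of $Y$ in $\wh W$, and let $W_T$ be the domain bounded by $\{r=T\}$. Then $c(W_T)=Tc(W_1)<\infty$. All these data depend only on $V$. We show that
\begin{equation}\label{eq:bound}
m\le64\,\kappa\,c(W_1)
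\end{equation}
whenever $V$ bounds an $m$-linked divisor $H$.

Choose $T$ so that $H$ is conical on $\{r\ge T\}$. The line bundle of $H$ has a section cutting out $H$, and $s$ trivializes the bundle over $\{r\ge T\}$. This trivialization extends, because $H^2(W,Y;\Z)=H_{2n-2}(W;\Z)=0$. So $s$ extends to a function $s=u+iv$ on $\wh W$, independent of $r$ for $r\ge T$, that cuts out $H$ transversally. The form $\beta$ extends with it to $\wh W\setminus H$. Set
\[
a=\frac{T}{2\kappa},\qquad \lambda_a=\lambda-a\beta .
\]
Then $d\lambda_a=d\lambda$. Let $Z$ and $Z_a$ be the Liouville fields of $\lambda$ and $\lambda_a$.

On $\{r\ge T\}$ we have $dr(Z_a)=\lambda_a(R)=r-a\beta(R)\ge T/2$. Next, $2\pi\beta=(u\,dv-v\,du)/|s|^2$ gives
\[
Z_a(|s|^2)=Z(|s|^2)-\frac a\pi\{u,v\},
\]
where the Poisson bracket is normalized by $\{x,y\}=1$ on $\C$. Along $H$ the first term vanishes, and $\{u,v\}>0$ because $H$ is symplectic. So $Z_a(|s|^2)<0$ near any compact part of $H$. Hence the backward flow $\phi^a_{-t}$ of $Z_a$ exists for all $t\ge0$, and it moves each compact subset of $\wh W\setminus H$ into $W_T$.

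Since $X$ is simply connected, $\iota^*\lambda_a=\epsilon\lambda_X+df$ for some function $f$. Put $\iota_t=\phi^a_{-t}\circ\iota$ and $\lambda_t=e^{-t}\epsilon\lambda_X$, and write $\iota_t^*\beta=d\theta_t$. Then
\[
\iota_t^*\lambda=\lambda_t+dg,\qquad g=e^{-t}f+a\theta_t .
\]
The immersions $\iota_t$ and $\iota$ identify the same pairs $x\ne y$. For such a pair, $\theta_t(y)-\theta_t(x)$ is the integral of $\beta$ over the double point loop. It is independent of $t$ and has absolute value at least $m$. Thus, for large $t$, the image of $\iota_t$ lies in $W_T$, and
\begin{equation}\label{eq:gap}
|g(y)-g(x)|>A:=am/2\quad\text{whenever }\iota_t(x)=\iota_t(y),\ x\ne y.
\end{equation}

Let $\phi^X$ and $\phi^W$ be the Liouville flows of $X$ and $\wh W$. Define
\begin{gather*}
\Psi\colon X\times[0,A]\times[1,2]\to W_{2T}\times\R^2,\\
\Psi(x,z,\rho)=\bigl(\phi^W_{\log\rho}\,\iota_t(x'),\ z-g(x'),\ \rho\bigr),\qquad x'=\phi^X_{-\log\rho}(x).
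\end{gather*}
The map $(w,z,\rho)\mapsto(\phi^W_{\log\rho}w,z,\rho)$ pulls $\lambda+\rho\,dz$ back to $\rho(\lambda+dz)$, and the same holds for $X$. Therefore $\Psi^*(\lambda+\rho\,dz)=\lambda_t+\rho\,dz$. By \eqref{eq:gap}, $\Psi$ is injective.

The rectangle $[0,A]\times[1,2]$ contains a disc of area $A/2$. So, for large $A'$, we get an exact symplectic embedding of $(X,\lambda_t)\times D(A/2)$ in $W_{2T}\times D(A')$. Since $c(X,\lambda_t)=\infty$, monotonicity and \eqref{eq:prod} give $A/4\le4Tc(W_1)$. As $A=Tm/4\kappa$, this is \eqref{eq:bound}.
\end{proof}

\begin{claim}\label{c:large}
For every $m\ge1$, there is a contact embedding $j_m$ formally isotopic to $j$ with $\mu(j_m(V))\ge m$.
\end{claim}

\begin{proof}
Write $X$ as a subcritical domain $X_0$ with $n$-handles attached along a link $\Lambda$. Form $M=S^{2n-1}\#\partial X_0$, with the sum taken away from $U_0$ and $\Lambda$. Apply Lemma \ref{lem:finger} to $\Lambda\subset M\setminus U_0$. Let $C$ be the cobordism from $S^{2n-1}$ made of $X_0$, the connecting $1$-handle, a long collar of $M$, and $n$-handles attached along $\Lambda_1$. It is flexible.

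For small $\delta$, the support of $C$ and the homotopy $\Lambda_t$ lie over $\cO=\{|z_n|>\delta\}$. Since $\Lambda_1$ is homotopic to $\Lambda$ there, $C_\cO$ has the simple homotopy type of $\cO\vee X$ relative to $\cO$. So $\cO\to C_\cO$ is a simple homotopy equivalence. In particular $\pi_1(C_\cO)=\Z$, generated by a meridian of $U_0$.

Lift $X_0$ to the universal cover of $C_\cO$. This lifts $\Lambda$, and $\Lambda_t$ lifts to a Legendrian isotopy. Extend it to a compactly supported contact isotopy, and cut off the symplectization of that isotopy inside the collar. This gives an embedded Lagrangian concordance from the lift of $\Lambda$ to the lift of $\Lambda_1$. Adding the cores of the handles, we obtain disjoint Lagrangian discs attached to $X_0$ along $\Lambda$.

By the Lagrangian neighborhood theorem, the union of $X_0$ and these discs has the same symplectic germ as the union of $X_0$ and the cores in $X$. The latter union contains the skeleton of $X$. Hence $(X,\epsilon\,d\lambda_X)$ embeds in the universal cover for small $\epsilon$. Its projection $\iota$ is an immersion in $C_\cO$ whose double point loops are all non-zero in $\pi_1(C_\cO)$.

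Now consider
\[
U^b=\{z_1=b\,z_n^m\}\cap S^{2n-1},\qquad b\ge0.
\]
The smooth complex hypersurface $\{z_1=bz_n^m\}$ is invariant under the flow $(e^{mt}z_1,e^tz_2,\dots,e^tz_n)$, so it is transverse to the sphere. The $U^b$ therefore form a contact isotopy starting at $\{z_1=0\}$, and each is contact isotopic to $U_0$. Fix $b>\delta^{-m}$. Then $|bz_n^m|>|z_1|$ on $\overline\cO$. So $U^b$ misses $\overline\cO$, and a loop in $\cO$ links $U^b$ exactly $m$ times as often as it links $U_0$.

Apply Lemma \ref{lem:shrink} to $U^b$ and to the union of $\overline\cO$ with the loose charts. Transplanting $C$ by the resulting embedding $e\colon\mathcal B\to Y$ gives a flexible $V$-concordance $C'$ from $Y$.

After applying the Liouville flow, we may assume that the divisor bounded by $V$ is conical outside $W$. It then extends along flow lines to a divisor $H'\subset\wh{W\cup C'}$ that misses the transplanted $C_\cO$. Each double point loop of $\iota$ is homotopic there to an essential loop in $e(\cO)$. That loop bounds a disc in $e(\mathcal B)$, whose intersection number with $H'$ is a non-zero multiple of $m$. So $H'$ is $m$-linked. Lemma \ref{lem:flex} carries $H'$ to an $m$-linked divisor in $\wh W$, bounded by the image of an embedding $j_m$ formally isotopic to $j$.
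\end{proof}

The numbers $\mu(j_m(V))$ are finite and unbounded, so they take infinitely many values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $F$ be a Liouville hypersurface for a contact form $\alpha$, with $\alpha|_F=\sigma\alpha_V$ on a collar $(1-\delta,1]\times V$ of $V=\partial F$. In the symplectization, take $\{r=1\}\times F$ away from the collar. Over the collar, continue it by the product of $V$ with a curve in the $(\sigma,r)$-plane along which $r\sigma$ has positive derivative, and which ends in the ray $\sigma=1$. The result is a divisor bounded by $V$. The conjecture is the case where $F$ is the cotangent disc bundle of the standard Legendrian unknot.
\end{proof}

\section{Proof of the overtwisted case}

A contact manifold is \emph{hypertight} if some contact form has no contractible closed Reeb orbit. We call a closed connected contact manifold \emph{protected} if it is the upper boundary of a Liouville cobordism from a non-empty closed hypertight manifold. This property passes to the upper boundary of any further Weinstein cobordism.

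Hypertight manifolds have non-zero contact homology, and Liouville cobordisms induce unital maps from the upper to the lower boundary \cite{Par}. So protected manifolds have non-zero contact homology. They are tight, because contact homology vanishes for overtwisted manifolds \cite{BvK,CMP}.

\begin{proposition}\label{prop:hyp}
Every closed contact manifold $M$, of any dimension, has a Liouville cobordism $C$ to a contact manifold $M_0$ with the following properties.
\begin{enumerate}
\item There are a retraction $\rho\colon C\to M$ and an isomorphism of complex bundles $TC\cong\rho^*(TC|_M)$ that is the identity over $M$.
\item There is a map $\vartheta$ from $C$ to a torus, constant on $M$, under which no closed Reeb orbit of $M_0$ becomes contractible.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on the dimension, treating each component separately. By \cite{Gir,HH}, $M$ is supported by an open book with Liouville page $F$ and exact, compactly supported monodromy $\phi$. Let $\Gamma=\partial F$, and let $(C_\Gamma,\Gamma_0,\rho_\Gamma,\vartheta_\Gamma)$ be given by the inductive hypothesis. If $M=S^1$, then $F$ is a point and $\Gamma$ and $C_\Gamma$ are empty; this starts the induction.

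Let $(A,\lambda_A)$ be a Liouville annulus obtained from a disc $D$ by adding a collar and a $1$-handle. Put $P=A\setminus\operatorname{int}D$. Choose a retraction $\rho_A\colon A\to D$ with $\rho_A(P)\subset\partial D$. Choose also a homotopy equivalence $\vartheta_A\colon A\to S^1$ that is constant on $D$.

The mapping torus $F_\phi\to\partial D$ carries a $1$-form $\lambda_\phi$ that is Liouville on each fibre and equals $\lambda_F$ near $\Gamma\times\partial D$. Let $\mathcal F\to P$ be its pull-back by $\rho_A$, and set
\[
C=\mathcal F\cup_{\Gamma\times P}(C_\Gamma\times A),
\]
with corners rounded. For $\phi=\mathrm{id}$ this is the complement of $F\times D$ in $(F\cup C_\Gamma)\times A$. Give the two pieces the forms $\lambda_\phi+K\lambda_A$ and $\lambda_{C_\Gamma}+K\lambda_A$. For large $K$, Thurston's argument shows that $C$ is a Liouville cobordism. Its lower boundary is $F_\phi\cup(\Gamma\times D)$ with the open book contact structure, that is, $M$. Its upper boundary $M_0$ is the union of $\Gamma_0\times A$ and a bundle over $\partial A$ with fibre $F\cup C_\Gamma$.

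Let $\rho$ be the natural map $\mathcal F\to F_\phi$ on the first piece and $\rho_\Gamma\times\rho_A$ on the second. The bundle $TC$ is the sum of the vertical bundle and $TA$. The vertical bundle is pulled back by $\rho$, by construction and by induction. A complex trivialization of $TD$ extends over $A$, so $TA$ is pulled back too. This proves (1).

Extend $\vartheta_\Gamma$ by a constant over $\mathcal F$, and put $\vartheta=(\vartheta_\Gamma,\vartheta_A)$. Over $\partial A$, the Reeb field of $M_0$ is transverse to the fibres, since they are symplectic. On $\Gamma_0\times A$, it is the Reeb field of $\Gamma_0$. On the rounded corner, it is tangent to the slices $\Gamma_0\times\partial A$, and on each slice it is a constant linear combination of the Reeb fields of $\Gamma_0$ and $\partial A$. So every closed orbit either winds non-trivially around $A$ or is a Reeb orbit of some $\Gamma_0\times\{\mathrm{pt}\}$. The first kind is detected by $\vartheta_A$ and the second by $\vartheta_\Gamma$. This proves (2).
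\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tight}]
Let $M$ be connected, of dimension $2n-1\ge5$. We find a protected contact structure in the given class. By \cite{BEM}, the class contains a contact structure $\xi$. Apply Proposition \ref{prop:hyp}, and put $\mathcal E=TC|_M$. By (2), $M_0$ is hypertight. By (1), $(M_0,\rho)$ and $(M,\mathrm{id})$ are bordant as manifolds equipped with a map to $M$ and a stable identification of the tangent bundle with the pull-back of $\mathcal E$.

Bordism is symmetric, so there is such a bordism $C'$ from $M_0$ to $M$. Surgery below the middle dimension makes the map $C'\to M$ $n$-connected \cite[Proposition 4]{Kreck}, \cite[\S2]{BCS}. This map is the identity on $M$, so the pair $(C',M)$ is $(n-1)$-connected. Since $n-1\le2n-4$, Wall's theorem \cite{Wall} shows that $C'$ is built from $M$ with handles of index at least $n$. Equivalently, it is built from $M_0$ with handles of index at most $n$.

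The map $SO(2n)/U(n)\to SO/U$ is $(2n-1)$-connected. So the stable complex structure of $C'$ comes from an almost complex structure extending the one given along $M_0$. By Eliashberg's theorem \cite[Theorem 13.1]{CiE}, $C'$ is a Weinstein cobordism from $M_0$ to a contact structure $\zeta$ on $M$ that is stably homotopic to $\xi$.

By the same connectivity, $\xi$ is homotopic to the connected sum of $\zeta$ with an almost contact structure on $S^{2n-1}$ that is stably standard. The bordism obstruction of \cite[Theorem 1.2]{BCS} depends only on the stable class, so this almost contact sphere has a Stein filling. Its boundary connected sum with $C'$ is the required cobordism.
\end{proof}

Now let $V\subset Y$ be null-homologous. By a \emph{$k$-fold cover} of $(Y,V)$ we mean the branched cover defined by a homomorphism $H_1(Y\setminus V)\to\Z/k$ that sends the oriented meridians to $1$. Such covers exist for all $k$. Near the branch locus, we write the projection as $(v,r,\theta)\mapsto(v,r/\sqrt k,k\theta)$, which preserves the normal form $\alpha_V+r^2d\theta$. This gives the cover its contact structure, which is unique up to contactomorphism \cite{Giro}.

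\begin{proposition}\label{prop:cover}
For every $p\ge2$, the inclusion $j$ is formally isotopic to a contact embedding $j_p$ for which some $p$-fold cover of $(Y,j_p(V))$ is protected.
\end{proposition}

\begin{proof}
Let $(\wt Y,\wt\xi)$ be a $p$-fold cover of $(Y,V)$. We also write $V$ for its branch locus.

\emph{Step 1: there is a $V$-concordance $C_1$ from $(\wt Y,\wt\xi)$ to a protected manifold.}
By the proof of Theorem \ref{thm:tight}, $\wt\xi$ is homotopic to a protected contact structure $\zeta$. The homotopy makes $V\subset(\wt Y,\zeta)$ a formal contact embedding. By the existence $h$-principle \cite{CPP}, it is formally isotopic to a genuine one. Pull $\zeta$ back by an ambient isotopy and apply the contact neighborhood theorem. We may then assume that $\zeta=\wt\xi$ near $V$, and that the two are homotopic relative to a neighborhood of $V$.

By \cite[\S8]{CMP}, there is a Weinstein structure on $S^{2n-1}\times[0,1]$ from an overtwisted sphere $S_{\ot}$ to the standard one. Transplanting it gives $V$-concordances
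\[
K_0\text{ from }(\wt Y,\wt\xi)\#S_{\ot}\text{ to }(\wt Y,\wt\xi),\qquad
K_1\text{ from }(\wt Y,\zeta)\#S_{\ot}\text{ to }(\wt Y,\zeta),
\]
where the sums are taken away from $V$. The two lower boundaries are overtwisted in the complement of $V$, and they are homotopic relative to a neighborhood of $V$. By \cite{BEM}, a contactomorphism that is the identity near $V$ identifies them.

Since $2(n-1)<2n-1$, a generic small contact isotopy makes the supports of $K_0$ and $K_1$ disjoint. Let $C_1$ be the transplant of $K_1$ to the upper boundary of $K_0$. It is a $V$-concordance, being a pushout of $K_1$ up to homotopy. Its upper boundary is also obtained from $(\wt Y,\zeta)$ by attaching the handles of $K_0$, so it is protected.

\emph{Step 2: pushing $C_1$ down.}
Order the handles of $C_1$ so that those of index $n$ come last. The deck group acts freely off $V$. By the same dimension count, a generic small contact isotopy makes the support of $C_1$ disjoint from its translates. The projection then embeds a neighborhood of the support in $Y\setminus V$. Transplanting gives a $V$-concordance $C$ from $Y$, whose cover consists of $p$ disjoint copies of the handles of $C_1$.

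Let $M$ be the level of $C$ above the subcritical handles, and let $\Lambda\subset M\setminus V$ be the attaching link of the $n$-handles. Replace $\Lambda$ by the link $\Lambda_1$ of Lemma \ref{lem:finger}. This gives a flexible $V$-concordance $C'$, with upper boundary $Y'$.

In the cover $\wt M$ of $M$, the handles of $C_1$ single out a lift $\wt\Lambda$ of $\Lambda$. Surgery on $\wt M$ along $\wt\Lambda$ gives the upper boundary of $C_1$ with some further subcritical handles attached, so the result is protected. By Lemma \ref{lem:finger}, $\wt\Lambda$ is Legendrian isotopic to a lift $\wt\Lambda_1$ of $\Lambda_1$. Hence surgery along $\wt\Lambda_1$ is protected as well. Further surgery along the other $p-1$ lifts of $\Lambda_1$ keeps it protected, and produces a $p$-fold cover of $(Y',V)$. Now apply Lemma \ref{lem:flex} to $C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ot}]
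Fix any null-homologous contact embedding of $V$ in $Y$, and a ball $B\subset V$ containing an overtwisted disc. The ball has a neighborhood $(B\times D^2_\epsilon,\alpha_V+r^2d\theta)$, where $\epsilon$ is the radius. Its preimage in any $k$-fold cover is $(B\times D^2_{\epsilon\sqrt k},\alpha_V+r^2d\theta)$. By \cite[Theorem 1.1 and \S3]{CMP}, this is overtwisted once the radius is large enough.

So, for each such embedding, only finitely many $k$ admit a tight $k$-fold cover. The set of these $k$ is an invariant of the contact pair. For the embedding $j_p$ of Proposition \ref{prop:cover}, it contains $p$. Hence the $j_p$ lie in infinitely many contact isotopy classes.
\end{proof}

\begin{remark}
Avdek \cite{Avdek} states that, in ambient dimension at least $7$, every overtwisted contact submanifold is stabilized in his sense. He also announces that double covers branched along stabilized unknots are overtwisted. By Proposition \ref{prop:cover}, the second statement cannot extend to all the submanifolds covered by the first. We use neither statement.
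\end{remark}

\section{Discussion of the remaining case}\label{s:rest}

Every contact submanifold of $S^{2n-1}$ is null-homologous. So Theorems \ref{thm:main} and \ref{thm:ot} leave open only those formal classes in the standard sphere in which $V$ is tight and no representative bounds a divisor. Tight manifolds without Liouville fillings are the basic example.

The constructions of the paper still apply to these classes. What is missing is a finiteness statement. The proof of Claim \ref{c:finite} needs the divisor to keep the backward Liouville flow complete, and the proof of Theorem \ref{thm:ot} needs large neighborhoods of $V$ to be overtwisted. We do not know whether every such class contains infinitely many contact isotopy classes.

\begin{thebibliography}{99}

\bibitem{ACS} S.~K. Ajij, R.~Chakraborty and B.~Sen, \emph{Contact domination}, arXiv:2502.13927.

\bibitem{Avdek} R.~Avdek, \emph{Stabilization of divisors in high-dimensional contact manifolds}, arXiv:2311.00435.

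\bibitem{BEM} M.~S. Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of overtwisted contact structures in all dimensions}, Acta Math. 215 (2015).

\bibitem{BvK} F.~Bourgeois and O.~van Koert, \emph{Contact homology of left-handed stabilizations and plumbing of open books}, Commun. Contemp. Math. 12 (2010).

\bibitem{BCS} J.~Bowden, D.~Crowley and A.~I. Stipsicz, \emph{The topology of Stein fillable manifolds in high dimensions I}, Proc. Lond. Math. Soc. 109 (2014).

\bibitem{BGMZ} J.~Bowden, F.~Gironella, A.~Moreno and Z.~Zhou, \emph{Tight contact structures without symplectic fillings are everywhere}, arXiv:2211.03680.

\bibitem{CE} R.~Casals and J.~B. Etnyre, \emph{Non-simplicity of isocontact embeddings in all higher dimensions}, Geom. Funct. Anal. 30 (2020).

\bibitem{CMP} R.~Casals, E.~Murphy and F.~Presas, \emph{Geometric criteria for overtwistedness}, J. Amer. Math. Soc. 32 (2019).

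\bibitem{CPP} R.~Casals, D.~Pancholi and F.~Presas, \emph{The Legendrian Whitney trick}, Geom. Topol. 25 (2021).

\bibitem{CiE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem{CFC} L.~C\^ot\'e and F.-S. Fauteux-Chapleau, \emph{Homological invariants of codimension 2 contact submanifolds}, arXiv:2009.06738.

\bibitem{DR} G.~Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).

\bibitem{El} Y.~Eliashberg, \emph{Legendrian and transversal knots in tight contact 3-manifolds}, in Topological methods in modern mathematics, Publish or Perish, 1993.

\bibitem{Giro} F.~Gironella, \emph{On some examples and constructions of contact manifolds}, Math. Ann. 376 (2020).

\bibitem{Gir} E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM, Vol.~II, Beijing, 2002.

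\bibitem{Gro} Y.~Groman, \emph{Floer theory and reduced cohomology on open manifolds}, Geom. Topol. 27 (2023).

\bibitem{GH} J.~Gutt and M.~Hutchings, \emph{Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18 (2018).

\bibitem{HH} K.~Honda and Y.~Huang, \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem{Kreck} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).

\bibitem{Laz} O.~Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020).

\bibitem{McL} M.~McLean, \emph{Local Floer homology and infinitely many simple Reeb orbits}, Algebr. Geom. Topol. 12 (2012).

\bibitem{Mur} E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem{MS} E.~Murphy and K.~Siegel, \emph{Subflexible symplectic manifolds}, Geom. Topol. 22 (2018).

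\bibitem{NP} K.~Niederkr\"uger and F.~Presas, \emph{Some remarks on the size of tubular neighborhoods in contact topology and fillability}, Geom. Topol. 14 (2010).

\bibitem{Oan} A.~Oancea, \emph{The K\"unneth formula in Floer homology for manifolds with restricted contact type boundary}, Math. Ann. 334 (2006).

\bibitem{Par} J.~Pardon, \emph{Contact homology and virtual fundamental cycles}, J. Amer. Math. Soc. 32 (2019).

\bibitem{Sei} P.~Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006, International Press, 2008.

\bibitem{SS} P.~Seidel and I.~Smith, \emph{The symplectic topology of Ramanujam's surface}, Comment. Math. Helv. 80 (2005).

\bibitem{Sik} J.-C. Sikorav, \emph{Quelques propri\'et\'es des plongements lagrangiens}, M\'em. Soc. Math. France 46 (1991).

\bibitem{Vit} C.~Viterbo, \emph{Functors and computations in Floer homology with applications, I}, Geom. Funct. Anal. 9 (1999).

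\bibitem{Wall} C.~T.~C. Wall, \emph{Geometrical connectivity I}, J. London Math. Soc. (2) 3 (1971).

\bibitem{Wendl} C.~Wendl, \emph{A hierarchy of local symplectic filling obstructions for contact 3-manifolds}, Duke Math. J. 162 (2013).

\bibitem{Zhou} Z.~Zhou, \emph{Infinite not contact isotopic embeddings in $(S^{2n-1},\xi_{\std})$ for $n\ge4$}, arXiv:2112.07905.

\end{thebibliography}
\end{document}
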